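\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\def\qed{\quad \vrule height7.5pt width4.17pt depth0pt}
\def\R{\mathbf{R}}
\def\one{\mathbf{1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Scaling limit and hitting properties\\ of a self-avoiding string}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equilibrium Langevin dynamics of a weakly self-avoiding chain of $N$ beads in $\R^d$, with a repulsion that does not depend on $N$. In every dimension $d\ge5$ we prove that the rescaled chain converges to Funaki's random string,
\[
\frac{\partial u}{\partial t}=\frac1{\sigma^2}\frac{\partial^2u}{\partial x^2}+\sqrt2\,\dot W .
\]
In particular its modes relax in times of order $N^2$, and a tagged bead obeys the $t^{1/4}$ law. We also show that the chain hits microscopic targets at a rate of order $N$ when $d\ge7$, but not when $d=5$ or $6$.
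\end{abstract}

\section{Introduction}\label{s1}

This paper concerns the motion of a long polymer that repels itself. The polymer is a chain of beads $X_0,\dots,X_N$ in $\R^d$ satisfying
\begin{equation}\label{sde}
\begin{split}
dX_i&=-\nabla_iH(X)\,dt+\sqrt2\,dW_i,\\
H(X)&=\frac12\sum_{k=1}^N|X_k-X_{k-1}|^2+\sum_{j\ge i+2}v(X_j-X_i),
\end{split}
\end{equation}
where the $W_i$ are independent Brownian motions. Neighbouring beads are joined by springs, the surrounding fluid supplies friction and noise, and the potential $v\ge0$ discourages two beads from occupying the same place.

When $v=0$ this is the linear Rouse model \cite{DE}, whose continuum limit is the random string of Funaki \cite{Fun}. Mueller and Tribe \cite{MT} showed that the string hits points exactly when $d<6$, is recurrent exactly when $d\le6$, and passes through itself exactly when $d<8$. A real polymer resists passing through itself, so one wants to know when the random string describes it. We prove the following for $d\ge5$ and any fixed, sufficiently weak repulsion. Precise statements are given in Theorems \ref{limit} and \ref{hit}.
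\begin{itemize}
\item The whole chain converges, on the time scale $N^2$, to the random string with free ends. The repulsion renormalizes the tension and leaves the friction unchanged.
\item On every intermediate scale the interior of the chain converges to the stationary pinned string of \cite{MT}. A single bead converges to fractional Brownian motion of index $1/4$.
\item The chain sweeps out new volume at a rate of order $N$ if $d\ge7$, and at a rate $o(N)$ if $d=5$ or $6$.
\end{itemize}
The first two statements confirm a prediction of the scaling theory of polymers \cite{dG,DE} in all dimensions above the upper critical dimension $4$. Diffusive scaling is not expected for $d\le4$. We do not treat strong repulsion, hard cores, or chains started far from equilibrium.

The following count shows where the difficulty lies. Two beads that are $\ell$ bonds apart touch with probability of order $\ell^{-d/2}$, and when they do they alter the tension in all the $\ell$ bonds between them. The restoring force therefore has variance of order $\sum_\ell\ell^{2-d/2}$ per bond, and this diverges for $d\le6$. In dimension $5$ the force due to long loops is much larger than the force that survives in the limit. Moreover, for $d\le7$ the limiting string crosses itself, so the chain must be shown to pass through its own barriers at negligible cost.

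The equilibrium shape of a self-avoiding chain above four dimensions is well understood. See Brydges and Spencer \cite{BS} and Hara and Slade \cite{HS} for lattice walks, and Avena, Bolthausen and Ritzmann \cite{ABR} for a model in $\R^d$ close to ours. These works use the lace expansion. Other approaches appear in \cite{DP,DMPS}, and our first equilibrium estimate shares with \cite{DMPS} the idea of settling for a slightly suboptimal exponent. Much less is known about the motion. Dynamics for the Edwards measure have been constructed using Dirichlet forms \cite{AKLN}. Mueller and Neuman \cite{MN} estimated the radius in a different model, where the whole history of a string is penalized. Convergence to the stochastic heat equation is known for interfaces with local interactions \cite{Zhu,GOS}, but our $H$ is neither convex nor local along the chain. The hitting theory that followed \cite{MT}, for example \cite{DKN,DMX,HLX}, likewise deals with Gaussian fields or local nonlinearities. We know of no earlier scaling limit for (\ref{sde}) with a fixed repulsion.

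The proof has two main steps. In section \ref{s4} we build, one scale at a time, a vector field that stretches the chain almost uniformly and whose divergence is almost a sum of local functions. It crosses each barrier at a speed inversely proportional to the Gibbs weight, as in the constant flux solution of a one dimensional diffusion, and it is switched off at the rare high barriers. This lets us replace the tension by a local function. In section \ref{s5} we replace any odd local function by a linear one. This is a Boltzmann--Gibbs principle in the sense of Brox and Rost \cite{BR}, and we obtain it by a contraction argument. Sections \ref{s2} and \ref{s3} prove the equilibrium estimates that we need. Sections \ref{s6} and \ref{s7} contain the two theorems. The rest of this introduction gives our hypotheses, a lemma on vector fields, and some notation.

Throughout, $d\ge5$ and $v$ is a non-negative radial $C^2$ function, supported in $\{|y|\le\rho\}$, with $v(0)>0$. Its strength is measured by the excluded volume
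\[
\varepsilon=\int_{\R^d}\big(1-e^{-v(y)}\big)\,dy,
\]
which is small when $v$ is either low or narrow. The bonds are $\eta_k=X_k-X_{k-1}$, and for an interval $I$ of integers we put $S_I=\sum_{k\in I}\eta_k$. The bond process is reversible for the probability measure
\[
\mu_N(d\eta)=Z_N^{-1}\exp\Big(-\sum_{I\subseteq[1,N],\,|I|\ge2}v(S_I)\Big)\prod_{k=1}^N\gamma(d\eta_k),
\]
where $\gamma$ is the standard Gaussian law. Its Dirichlet form is $E|\nabla f|^2$, the gradient being taken in the bead positions. We always start the bonds with law $\mu_N$, independently of the noise.

Write $\partial_k$ for the derivative in the first coordinate of $\eta_k$. By a \emph{field} we mean an operator $V=\sum_kw_k\partial_k$ whose coefficients are bounded Borel functions of the bonds. Summation by parts gives
\begin{equation}\label{parts}
Vf=\sum_i\Big(\sum_{k\le i}w_k\Big)\frac{\partial f}{\partial X_i^1},
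\end{equation}
and we call $\sum_{k\le i}w_k$ the \emph{displacement} of bead $i$. We say that $V$ has \emph{divergence} $G$ if $E[Vf]=E[fG]$ under $\mu_N$ for all bounded Lipschitz $f$. For example $\partial_k$ has divergence $\partial_kH$, the tension in bond $k$. The words even and odd refer to the symmetry $\eta\mapsto-\eta$.

Errors that are small only in $L^1$ need not cancel when many of them are added. The next lemma turns such an error into a bounded one.

\begin{lemma}\label{prune}
Let $V$ have even coefficients and divergence $G+\Delta$, where $G,\Delta\in L^1$ and $G$ is odd. Let $M\ge1$. There are even functions $\zeta,\zeta'$ with values in $[0,1]$, and an odd function $R$, such that $\zeta V$ has divergence $\zeta'G+R$ and
\[
E[1-\zeta]\le M^{-1},\qquad E[1-\zeta']\le M^{-1},\qquad\|R\|_\infty\le M\|\Delta\|_1 .
\]
\end{lemma}
\textbf{Proof.} Ignore parity at first. The triples $(\zeta,\zeta',R)$ obeying the stated bounds form a convex, weak$^*$ compact subset of $(L^\infty)^3$. We want one for which
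\begin{equation}\label{want}
E[\zeta Vf]-E[f(\zeta'G+R)]=0
\end{equation}
for all $f$. Given a single $f\ne0$, let $\bar f$ be its truncation at $\pm M\|f\|_1$, and take
\[
\zeta=\one(\bar f=f),\qquad\zeta'=\bar f/f,\qquad R=\mathrm{sgn}(f)\,E[\bar f\Delta]/\|f\|_1,
\]
with $0/0=1$. The bounds hold by Markov's inequality, and (\ref{want}) is the identity $E[V\bar f]=E[\bar f(G+\Delta)]$. Given $f_1,\dots,f_m$, the vectors of left hand sides of (\ref{want}) form a compact convex subset of $\R^m$. No linear functional strictly separates this set from $0$, by the case of a single $f$, so it contains $0$. Compactness gives a triple that works for all $f$. Finally, replace $\zeta,\zeta'$ by their even parts and $R$ by its odd part. \qed

\medskip
A \emph{chain} is an interval of integers whose bonds have the law $\mu_n$ of the appropriate length. If $F$ depends only on the bonds in an interval $I$, called its \emph{window}, then $\|F\|_{(p)}$ is the supremum of its $L^p$ norms over all chains containing $I$. The shift by $k$ is $\tau_k$. Constants $C,c>0$ depend only on $d$ and on the order of the moment being estimated. Constants $K$ may also depend on $v$ and on other fixed data, but never on the length of the chain or on a position in it.

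\section{The stationary chain}\label{s2}

To \emph{cut} a chain at a bead is to delete all interactions between beads on opposite sides of it. This replaces $\mu_{m+n}$ by $\mu_m\otimes\mu_n$. We write $\tilde E$ for expectation in a cut chain. If $\Xi\le1$ is the product of the deleted factors $e^{-v(S_I)}$, then $\mu_{m+n}$ has density $\Xi/\tilde E\,\Xi$ with respect to the cut law, and $\tilde E\,\Xi=Z_{m+n}/Z_mZ_n$. Let $p_n$ be the density of $S_{[1,n]}$ under $\mu_n$.

\begin{lemma}\label{cut}
Given $\theta\in(0,1/2]$ there is $\varepsilon_0(d,\theta)\in(0,1]$ such that, for $\varepsilon\le\varepsilon_0$ and all $m,n$,
\[
Z_{m+n}\ge(1-\theta)Z_mZ_n,\qquad\|p_n\|_\infty\le Cn^{-9/4}.
\]
\end{lemma}
\textbf{Proof.} We use the following case of Theorem 1 of Bobkov and Chistyakov \cite{BC}: a sum of $k$ independent vectors in $\R^d$, each with density at most $M$, has density at most $(e/k)^{d/2}M$. Since $d/2>9/4$, we can fix $k\ge2$ with $2(e/k)^{d/2}(2k)^{9/4}\le1$. We may assume $(1-\theta)^{-k}\le2$. Put $c_1=2k^{9/4}$, and suppose that both assertions, with $C=c_1$, hold for chains shorter than $N$.

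Let $m+n=N$. Under $\mu_m$, the sum of the first or last $a$ bonds has density at most $2p_a$. So if $I$ has $a$ bonds on one side of the cut and $b$ on the other, then $S_I$ has density at most $2c_1(a\vee b)^{-9/4}$ in the cut chain. Hence
\begin{equation}\label{xi}
1-\tilde E\,\Xi\le2c_1\varepsilon\sum_{a,b\ge1}(a\vee b)^{-9/4},
\end{equation}
which is at most $\theta$ for small $\varepsilon$. If $N<k$, cutting at every bead gives $\|p_N\|_\infty\le2\le c_1N^{-9/4}$. Otherwise cut into $k$ pieces of length at least $N/2k$, to get
\[
\|p_N\|_\infty\le2(e/k)^{d/2}c_1(N/2k)^{-9/4}\le c_1N^{-9/4}.\qed
\]

From now on $\varepsilon\le\varepsilon_0(d,\theta)$. We shall decrease $\theta$ finitely many times, in a way depending only on $d$. We use two consequences of the lemma constantly. Each cut costs at most a factor $2$ in an upper bound for a non-negative function. Each cut also changes the law by at most $2\theta$ in total variation norm.

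\begin{lemma}\label{mix}
Let $A$ and $A'$ be the bonds to the left and right of a gap of $g$ consecutive bonds. The law of $(A,A')$ is within $C(1+g)^{-1/4}$ of the product of its marginals. If the windows of $F$ and $F'$ are separated by $g$ bonds, then
\begin{equation}\label{cov}
|\mathrm{Cov}(F,F')|\le C(1+g)^{-1/8}\|F\|_{(2)}\|F'\|_{(2)}.
\end{equation}
If two chains both extend at least $g$ bonds beyond the window of $F$ on each side, then the corresponding expectations satisfy
\begin{equation}\label{ends}
|EF-E'F|\le C(1+g)^{-1/8}\|F\|_{(2)}.
\end{equation}
\end{lemma}
\textbf{Proof.} Let $\beta(g)$ be the supremum of the distance in the first assertion, over all chains and all gaps of length at least $g$. A single cut shows that $\beta(g)\le6\theta$.

Cut at a bead that has at least $2\ell$ bonds of the gap on each side. Let $\Xi'$ consist of those factors of $\Xi$ that involve only the $\ell$ bonds on each side of the cut. As in (\ref{xi}), $\tilde E|\Xi-\Xi'|\le C\ell^{-1/4}$. In the cut chain let $P,P'$ be the laws of these two groups of $\ell$ bonds, and let $P_A,P'_{A'}$ be their conditional laws given $A,A'$. The mean norms of $P_A-P$ and $P'_{A'}-P'$ are at most $\beta(\ell)$. Expanding $P_A\otimes P'_{A'}$ about $P\otimes P'$ gives
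\[
\tilde E[\Xi'\mid A,A']=h_0+h_1(A)+h_2(A')+h_{12}(A,A').
\]
Here $h_0\ge1/2$ is constant, $h_1$ and $h_2$ are centred with $L^1$ norm at most $\beta(\ell)$, and $\|h_{12}\|_1\le\beta(\ell)^2$. So the density of the true law of $(A,A')$, relative to its cut law, is within $C\beta(\ell)^2+C\ell^{-1/4}$ in $L^1$ of the product density $(1+h_1/h_0)(1+h_2/h_0)$. For small $\theta$ this gives
\[
\beta(4\ell)\le C\beta(\ell)^2+C\ell^{-1/4}\le\tfrac12\beta(\ell)+C\ell^{-1/4},
\]
and so $\beta(g)\le C(1+g)^{-1/4}$. The same computation now shows that the cut changes the law of $(A,A')$ by at most $C\ell^{-1/4}$.

The law of $(A,A')$ and the product of its marginals both have density at most $4$ with respect to $\mu_{|A|}\otimes\mu_{|A'|}$. These densities therefore differ by at most $2\beta(g)^{1/2}$ in $L^2$, which gives (\ref{cov}). For (\ref{ends}), cut both chains at distance $\lfloor g/2\rfloor$ on each side of the window, and pass from $L^1$ to $L^2$ in the same way. \qed

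\medskip
The next lemma follows a classical doubling argument for mixing sequences \cite{Ibr}. Note that odd functions have mean zero in every chain.

\begin{lemma}\label{sums}
Let $F_1,\dots,F_m$ be odd, and let $p\ge2$ be an integer. If their windows are disjoint, then $\|\sum F_k\|_{(p)}\le C\sqrt m\max\|F_k\|_{(p)}$. If instead the window of $F_k$ lies in $[k,k+w)$, then
\begin{equation}\label{overlap}
\Big\|\sum F_k\Big\|_{(p)}\le C\sqrt{mw}\,\max\|F_k\|_{(p)}.
\end{equation}
\end{lemma}
\textbf{Proof.} Let $b_p(m)$ be the best constant that can replace $C\sqrt m$ for at most $m$ disjoint windows. Removing $\lceil m^{1/4}\rceil$ terms from the middle of a sum and using (\ref{cov}) gives
\[
b_2(2m)\le\sqrt2\,(1+Cm^{-1/32})\,b_2(m)+2m^{1/4}.
\]
Hence $b_2(m)\le C\sqrt m$. If $F$ and $F'$ have disjoint windows, a cut between them shows that
\begin{equation}\label{binom}
E|F+F'|^p\le\|F\|_{(p)}^p+\|F'\|_{(p)}^p+2\sum_{q=1}^{p-1}\binom pq\|F\|_{(q)}^q\|F'\|_{(p-q)}^{p-q}.
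\end{equation}
By induction on $p\ge3$ we get $b_p(2m)^p\le2b_p(m)^p+Cm^{p/2}$, and so $b_p(m)\le C\sqrt m$. For (\ref{overlap}), split the sum into residue classes modulo $w$. \qed

\medskip
Let $\mathcal A$ be the space of odd real functions of finitely many bonds which have Gaussian moments of all orders. For $F\in\mathcal A$, let $F_I$ be the sum of those translates of $F$ whose windows lie in $I$.

\begin{prop}\label{static}
For $F\in\mathcal A$, the limit $\|F\|_*^2=\lim_{|I|\to\infty}E[F_I^2]/|I|$ exists, uniformly over chains containing $I$. The diffusively rescaled partial sums of the $\tau_kF$ converge to Brownian motion of variance $\|F\|_*^2$. The constant $\sigma^2=\|\eta_1^1\|_*^2$ lies in $[1/2,3/2]$, and
\begin{equation}\label{local}
|\hat p_n(\xi)|\le C\theta+Ce^{-cn(1\wedge|\xi|^2)},\qquad\|p_n\|_\infty\le Cn^{-d/2}.
\end{equation}
\end{prop}
\textbf{Proof.} Let $b_n$ be the second moment of $F_{[1,n]}$ under $\mu_n$. Trimming $\sqrt n$ bonds from each end of an interval $I$ changes $F_I$ by $O(n^{1/4})$ in norm, by Lemma \ref{sums}. Apply (\ref{ends}) to the squares of trimmed sums, and (\ref{cov}) to pairs of them. We find that $E[F_I^2]=b_{|I|}+O(|I|^{15/16})$ in every chain, and that
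\[
|b_{m+n}-b_m-b_n|=O\big((m+n)^{15/16}\big).
\]
By the lemma of de Bruijn and Erd\H os \cite{dBE} on nearly subadditive sequences, $b_n/n$ converges. Doubling shows that the error is $O(n^{-1/16})$. The rescaled partial sums are tight by Lemma \ref{sums}. Any limit is continuous and centred, has linear variance, and has independent increments by Lemma \ref{mix}. It is therefore a Brownian motion.

For $F=\eta_1^1$ the constants above depend only on $d$. For each fixed $n$ we have $b_n/n\to1$ as $\theta\to0$. So for small $\theta$ we have $b_n/n\in[1/2,3/2]$ for all $n$.

Given $\xi\ne0$, let $m=1\vee\lfloor c_2/|\xi|^2\rfloor$, where $c_2=c_2(d)$ is small. Then $|\hat p_m(\xi)|\le1-c$. For $|\xi|^2\le c_2$ this follows from the bounds on the second and fourth moments, and otherwise from the fact that $p_1$ is Gaussian. A cut gives $|\hat p_n(\xi)|\le(1-c)|\hat p_{n-m}(\xi)|+2\theta$, and iteration proves the first bound in (\ref{local}).

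Let $Q_n=n^{d/2}\|p_n\|_\infty$. Cut into three nearly equal pieces and use Fourier inversion, separating $|\xi|\le R/\sqrt n$ from the remaining frequencies. On the latter, apply the first bound to one factor, and apply Plancherel's theorem with $\|p_m\|_2^2\le\|p_m\|_\infty$ to the other two. For $n\ge R^2\ge12$ this gives
\[
Q_n\le CR^d+C(\theta+e^{-cR^2})\max_{m<n}Q_m .
\]
Taking $R$ large and $\theta$ small shows that $Q_n\le C$. \qed

\section{Double points}\label{s3}

Call an interval $I$ a \emph{contact} if $|S_I|\le\rho$. For an interval $J$, let $D_J$ be the number of contacts containing $J$. Long contacts are rare, and the next lemma says that they occur in small clusters.

\begin{lemma}\label{contacts}
In any chain with at most nine cuts, $E[D_J^p]\le K|J|^{2-d/2}$ for each integer $p\ge1$.
\end{lemma}
\textbf{Proof.} We begin with the usual moment bound for intersections. Let $(Y_i)$ and $(Y'_i)$ be independent. Suppose that each is, up to sign, the sequence of partial sums of the bonds of a chain with boundedly many cuts, read in one direction from some bead. We claim that
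\[
T=\#\{(i,l):|Y_i-Y'_l|\le2\rho\}
\]
has bounded moments of all orders. For $y\in(\mathbf Z^d)^q$ and $\rho'=2\rho+\sqrt d$ put
\[
\kappa(y)=\sum_{i_1\le\dots\le i_q}P\big(|Y_{i_r}-y_r|\le\rho'\mbox{ for all }r\big),
\]
and define $\kappa'$ similarly. Ordering the indices and using the Cauchy--Schwarz inequality gives $E[T^q]\le(q!)^2\|\kappa\|_{\ell^2}\|\kappa'\|_{\ell^2}$. If $\tilde Y$ is an independent copy of $Y$, then
\[
\|\kappa\|_{\ell^2}^2\le K\sum P\big(|Y_{i_r}-\tilde Y_{l_r}|\le2\rho'\mbox{ for all }r\big),
\]
the sum being over pairs of ordered sequences. Cut both chains at these indices and use (\ref{local}). The sum is at most $K(\sum_{a,b\ge0}(1+a+b)^{-d/2})^q$, which proves the claim.

Let $\ell=2^s|J|$ with $s\ge0$. An interval containing $J$, with length in $[\ell,2\ell)$, contains one of two fixed intervals $J'$ of length $\lceil\ell/2\rceil$. Cut at the ends of $J'$. The number of such contacts containing $J'$ is at most
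\[
D=\#\{(a,b)\in[0,2\ell]^2:|A_a+S_{J'}+A'_b|\le\rho\},
\]
where $A,A'$ are the partial sums on the two sides of $J'$. If $(a,b)$ is counted, then $D\le T_{ab}$, the number of $(a',b')$ with $|A_{a'}-A_a+A'_{b'}-A'_b|\le2\rho$. Now $T_{ab}$ is independent of $S_{J'}$, and is at most a sum of four variables like $T$. By (\ref{local}), $\tilde E[D^p]\le K\ell^{2-d/2}$. Minkowski's inequality, summed over $s$, finishes the proof. \qed

\begin{lemma}\label{crowd}
For fixed $R$, the number of beads within distance $R$ of $X_i$ has exponential moments of all orders, bounded uniformly in $i$ and $N$.
\end{lemma}
\textbf{Proof.} Cover the ball of radius $R$ by finitely many sets $Q$ such that $v\ge v(0)/2$ on $Q-Q$. Suppose that the beads $i_1<\dots<i_m$, all to the right of $i=i_0$, lie in $X_i+Q$. Cut at $i_0,\dots,i_m$, but keep the factors $e^{-v}$ for the pairs $(i_r,i_s)$ with $s\ge r+2$. The probability of this event is at most
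\[
2^{m+1}e^{-v(0)(m-1)(m-2)/4}\prod_{r=1}^mK(i_r-i_{r-1})^{-d/2}.
\]
Its sum over the indices decays faster than any exponential in $m$. The beads to the left are treated in the same way. \qed

\section{Stretching the chain}\label{s4}

The field $\sum_{k\in B}\partial_k$ stretches an interval $B$ uniformly, but in low dimensions its divergence is too large. We now show that a small change of the coefficients repairs this. If $G$ has window $[1,n]$ and $|B|=n$, we write $G(B)$ for its translate to $B$.

\begin{prop}\label{stretch}
Let $\delta>0$. There is an integer $i$, and for each $j\ge i$ an integer $n_j$ and an odd function $G_j$ with window $[1,n_j]$, such that $2^{-j}n_j$ converges to a limit in $[1,2]$ and the following hold.
\begin{itemize}
\item[(a)] There are a bounded odd function $\Gamma$ with window $[1,n_i]$, and sets $P_j\subseteq[0,n_j-n_i]$ of size $2^{j-i}$, such that
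\[
\Big\|G_j-\sum_{p\in P_j}\tau_p\Gamma\Big\|_{(2)}\le\delta2^{j/2}.
\]
\item[(b)] Let $B_1,B_2$ be adjacent intervals of length $n_j$ in any chain. There are fields $V^b=\sum_{k\in B_b}w_k\partial_k$, for $b=1,2$, with
\[
\sum_{k\in B_1}w_k=\sum_{k\in B_2}w_k,\qquad\sum_{k\in B_1\cup B_2}\|w_k-1\|_2\le\delta n_j .
\]
The divergence of $V^b$ is in $L^2$. Its $L^1$ distance from $G_j(B_b)$ is $o(2^{j/2})$ as $j\to\infty$, uniformly over chains and positions.
\end{itemize}
\end{prop}
\textbf{Proof.} Let $j_0$ be large, and put
\[
g_j=\lceil2^j/j^2\rceil,\qquad n_{j_0}=2^{j_0},\qquad n_j=2n_{j-1}+2g_j\quad(j>j_0).
\]
Then $2^{-j}n_j$ increases to a limit that is at most $1+C/j_0$. A \emph{block of level $j$} is an interval of $n_j$ bonds. Its first and last $g_j$ bonds are its \emph{buffers}, and the rest is its \emph{core}. For $j>j_0$ the core consists of two adjacent blocks of level $j-1$, its \emph{children}. A bond is \emph{active} if it lies in the core of a descendant of level $j_0$. The fraction of inactive bonds is at most $C/j_0$.

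\medskip\noindent\textbf{Step 1: the construction.} We define fields $V_j=\sum\omega^j_k\partial_k$ on the chain $[1,n_j]$, with odd divergences $G_j\in L^4$. The coefficients will be even and non-negative, and will vanish on inactive bonds. Put $s_j=\sum_k\omega^j_k$. At level $j_0$ let $\omega_k=1$ on the core, so that $G_{j_0}$ is the sum of $\partial_kH$ over the core.

Suppose that $V_j$ is defined, and let $B_1,B_2$ be adjacent blocks of level $j$ in some chain. Let $\mathcal P$ be the set of intervals of the chain which, for $b=1$ or $2$, meet the core of $B_b$ without being contained in $B_b$. Each of them contains one of the four buffers. Let $D$ be the number of contacts in $\mathcal P$. Put
\[
U=\sum_{I\in\mathcal P}v(S_I),\qquad a=e^U\chi(U-\sqrt j),
\]
where $\chi$ is a fixed smooth decreasing function equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

The density of $e^U\mu_N$ is the density of $\mu_{n_j}$ on $B_b$, times a factor that does not depend on the core of $B_b$. So we may integrate by parts in $B_b$ with the other bonds fixed. Let $\alpha$ be either $1$ or $2^{-j}s_j(B_{3-b})$. Using the test function $f\chi(U-\sqrt j)$, we find that $a\alpha V_j(B_b)$ has divergence $\alpha G_j(B_b)+\Delta$, where
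\begin{equation}\label{delta}
\Delta=(a-1)\alpha\,G_j(B_b)-e^U\chi'(U-\sqrt j)\,\alpha\,V_j(B_b)U .
\end{equation}

To define the next level, let the chain be a block of level $j+1$ with children $B_1,B_2$, and take $\alpha=1$. Apply Lemma \ref{prune} with $M=j^8$ to the sum of the two fields. This gives
\begin{equation}\label{next}
V_{j+1}=\zeta a\big(V_j(B_1)+V_j(B_2)\big),\qquad G_{j+1}=\zeta'\big(G_j(B_1)+G_j(B_2)\big)+R .
\end{equation}

\medskip\noindent\textbf{Step 2: the coefficients.} In Steps 2 and 3, $\tilde E$ refers to the chain cut at the ends of all buffers and children of $B_1$ and $B_2$. We have
\begin{equation}\label{cond}
\tilde E[D\mid\mbox{the two cores}]\le Kj^52^{-j/2}.
\end{equation}
Indeed $\mathcal P$ contains at most $Cn_j^2$ intervals of length at most $8n_j$. Each contains a buffer, which is independent of everything else, so it is a contact with conditional probability at most $Kg_j^{-5/2}$. For $\ell>8n_j$ there are at most $2\ell$ intervals of length $\ell$. Each has at least $\ell/4$ bonds in one of the two outer pieces, so it is a contact with conditional probability at most $K\ell^{-5/2}$. Summing gives (\ref{cond}).

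Fix an active bond $k$. By (\ref{next}), $\omega^j_k=\prod_{j_0\le l<j}\zeta_la_l$, where $\zeta_l,a_l$ are the multipliers belonging to the block of level $l+1$ that contains $k$. Let $\mathcal E_l$ be the event that the corresponding $U$ is positive. Then $a_l=1$ off $\mathcal E_l$, and $a_l\le e^{\sqrt l+1}$ always. The events $\mathcal E_{l'}$ with $l'\le l-2$ are determined by the block of level $l-1$ containing $k$, which lies in a core at level $l$. Hence cutting and (\ref{cond}), applied from the top level downwards, show that in any chain
\[
P\Big(\bigcap_{l\in\Lambda}\mathcal E_l\Big)\le\prod_{l\in\Lambda}Kl^52^{-l/2}
\]
for every set $\Lambda$ of levels of equal parity. Separate the two parities by the Cauchy--Schwarz inequality, and expand the products. This yields
\[
\|\omega^j_k\|_{(8)}^8\le\prod_{l\ge j_0}\big(1+Ke^{16\sqrt l}\,l^52^{-l/2}\big)\le2
\]
when $j_0$ is large. Also $E[1-\zeta_l]\le4l^{-8}$ in any chain. So $\prod_{i\le l<j}\zeta_la_l\to1$ in probability as $i\to\infty$, uniformly in $j$. It follows that, uniformly in $j$ and in active $k$,
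\begin{equation}\label{omega}
\|\omega^j_k-1\|_{(6)}\to0\mbox{ as }j_0\to\infty,\qquad\|\omega^j_k-\omega^i_k\|_{(6)}\to0\mbox{ as }i\to\infty .
\end{equation}
Here $i\le j$, and $\omega_k^i$ is the coefficient of $k$ in its block of level $i$.

For fixed $i$, consider the average of $2^{-i}s_i$ over the $2^{j-i}$ descendants of level $i$. By (\ref{cov}) and (\ref{ends}) it converges in $\|\cdot\|_{(2)}$ to a constant as $j\to\infty$. With the second part of (\ref{omega}), this shows that there is a constant $\bar s$ such that
\begin{equation}\label{lln}
\|2^{-j}s_j-\bar s\|_{(2)}\to0 .
\end{equation}

\medskip\noindent\textbf{Step 3: the error at one level.} We claim that, for both choices of $\alpha$,
\begin{equation}\label{error}
\|\Delta\|_1\le Kj^{-10}\big(2^{j/2}+\|G_j\|_{(2)}\big).
\end{equation}
Cutting at the three ends of $B_1,B_2$ deletes every term of $U$. Therefore
\begin{equation}\label{dom}
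e^U\mu_N\le8\times(\mbox{the law cut at these three beads}).
\end{equation}
We have $|a-1|\le e^U\one(D>0)$. By (\ref{dom}), the Cauchy--Schwarz inequality and Lemma \ref{contacts}, the first term of (\ref{delta}) has $L^1$ norm at most $Kg_j^{-1/4}\|G_j\|_{(2)}$.

Next, $|V_j(B_b)U|\le Ks_j(B_b)D$, and $\chi'(U-\sqrt j)$ vanishes unless $D\ge\sqrt j/\|v\|_\infty$. So the second term has $L^1$ norm at most
\begin{equation}\label{second}
K2^{-j}E\Big[e^U\big(2^j+s_j(B_1)\big)\big(2^j+s_j(B_2)\big)D\,\one\big(D\ge\sqrt j/\|v\|_\infty\big)\Big].
\end{equation}
Let $t_b$ be $2^j$ plus the sum of $s_{j-1}$ over the children of $B_b$. Let $U_b$ be the energy used in constructing $V_j(B_b)$ from these children. By (\ref{next}), $2^j+s_j(B_b)\le e^{U_b}t_b$. When $j=j_0$, take $U_b=0$ and $t_b=2^{j+1}$. Apply (\ref{dom}) first to the whole chain, to remove $e^U$, and then inside each $B_b$, to remove $e^{U_b}$. Thus (\ref{second}) is at most
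\[
K2^{-j}\,\tilde E[t_1^2t_2^2D]^{1/2}\;\tilde E\big[D\,\one\big(D\ge\sqrt j/\|v\|_\infty\big)\big]^{1/2}.
\]
The $t_b$ depend only on the cores, so the first expectation is at most $K2^{4j}j^52^{-j/2}$, by Step 2. By Lemma \ref{contacts} and Markov's inequality, the second is at most $Kj^{-25}2^{-j/2}$. This proves (\ref{error}).

\medskip\noindent\textbf{Step 4: summing the errors.} Now $j_0$ is fixed and $K$ may depend on it. Let $A_j=1+2^{-j/2}\|G_j\|_{(4)}$. In (\ref{next}) we have $\|1-\zeta'\|_{(4)}\le Cj^{-2}$, and (\ref{error}) gives $\|R\|_\infty\le Kj^{-2}2^{j/2}A_j$. So the odd function $G_{j+1}-G_j(B_1)-G_j(B_2)$ has norm $\|\cdot\|_{(2)}$ at most $Kj^{-2}2^{j/2}A_j$. Telescoping, and applying Lemma \ref{sums} at each level, we get
\begin{equation}\label{tele}
\Big\|G_j-\sum_BG_i(B)\Big\|_{(2)}\le K2^{j/2}\sum_{l=i}^{j-1}l^{-2}A_l,
\end{equation}
where $B$ runs over the descendants of level $i$. By (\ref{binom}),
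\[
\|G_j(B_1)+G_j(B_2)\|_{(4)}\le1.2\,\|G_j\|_{(4)}+C\|G_j\|_{(2)}.
\]
Use $0\le\zeta'\le1$, and bound $\|G_j\|_{(2)}$ by (\ref{tele}) with $i=j_0$. We obtain
\[
A_{j+1}\le0.9A_j+K+K\sum_{l=j_0}^jl^{-2}A_l .
\]
Iterating the first term and applying the discrete Gronwall inequality shows that $A_j$ is bounded. Hence the right hand side of (\ref{tele}) is at most $K2^{j/2}/i$.

The functions required by the proposition are the $\bar sG_j$. Part (a) follows by taking $i$ large and letting $\Gamma$ be a truncation of $\bar sG_i$ at a high level. For (b) take
\[
V^b=a\,2^{-j}s_j(B_{3-b})\,V_j(B_b).
\]
For both values of $b$ the coefficients sum to $a2^{-j}s_j(B_1)s_j(B_2)$. On an active bond, each of the three factors $a$, $2^{-j}s_j$ and $\omega^j_k$ tends to $1$ in $L^6$ as $j_0\to\infty$, by Lemma \ref{contacts} and (\ref{omega}). So the bound on $\sum\|w_k-1\|_2$ holds if $j_0$ was chosen large enough. The statement about the divergence follows from (\ref{delta}), (\ref{error}) and (\ref{lln}). \qed

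\section{Replacement results}\label{s5}

Let $L$ be a large parameter. For $h\in L^2(\mu_N)$ put
\[
[h]=\sup_{t\le1}E\Big|\int_0^th(\eta(L^2s))\,ds\Big| .
\]
Clearly $[h]\le\|h\|_1$. We also have the bound of Kipnis and Varadhan \cite{KV}:
\begin{equation}\label{kv}
\mbox{if }|E[hf]|\le A\|\nabla f\|_2\mbox{ for all }f\in C_c^\infty,\mbox{ then }[h]\le\sqrt2A/L .
\end{equation}
Indeed the spectral theorem shows that $\int_0^Th(\eta(s))\,ds$ has second moment at most $2TA^2$.

Call a sequence $\psi$ \emph{admissible} if $|\psi_k|\le1$, $|\psi_{k+1}-\psi_k|\le1/L$, and $\psi$ is supported in an interval of length at most $L$ lying at least $\sqrt L$ bonds from the ends of the chain. For $F\in\mathcal A$ put
\[
[[F]]=\limsup_{L\to\infty}\ \sup_{N,\psi}\Big[L^{-1/2}\sum_k\psi_k\tau_kF\Big],
\]
the supremum being over all chains and admissible sequences.

\begin{prop}\label{bg}
For every $F\in\mathcal A$ we have $\inf_{z\in\R^d}[[F-z\cdot\eta_1]]=0$.
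\end{prop}
\textbf{Proof.} Call this infimum $\mathcal N(F)$. It is a seminorm. If $F$ has a window of length $w$, then (\ref{overlap}) gives
\begin{equation}\label{window}
[[F]]+\|F\|_*\le C\sqrt w\,\|F\|_{(2)}.
\end{equation}
Let $n'\sim n$ be the number of terms in $F_{[1,n]}$. Since $\psi$ varies slowly, $[[F-F_{[1,n]}/n']]=0$. Applying (\ref{window}) to $F_{[1,n]}$ and letting $n\to\infty$ gives $[[F]]\le C\|F\|_*$. So there is a least constant $K_0<\infty$ such that $\mathcal N\le K_0\|\cdot\|_*$ on $\mathcal A$. We shall prove that $K_0\le K_0/2$.

By subtracting a projection and normalizing, it suffices to treat an $F$ with $\|F\|_*=1$ which is orthogonal, for $\|\cdot\|_*$, to the coordinates of $\eta_1$. By Proposition \ref{static}, $n^{-1/2}F_{[1,n]}$ and $n^{-1/2}S_{[1,n]}$ then converge, with all moments, to independent Gaussian variables.

Let $n$ be a large multiple of $4$. Call $X_1,\dots,X_{n-1}$ the interior beads, and let $\mathcal O$ be the event that they all lie within distance $n$ of $X_0$. Its probability tends to $1$. For $M\ge1$ put
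\[
\Phi=F_{[1,n]}\one\big(|F_{[1,n]}|\le M\sqrt n\big)\one(\mathcal O).
\]
For large $n$ we have $\|\Phi\|_{(4)}\le C\sqrt n$ and $\|F_{[1,n]}-\Phi\|_{(2)}\le C\sqrt n/M$. Let $\mathcal G$ be generated by $\mathcal O$, $S_{[1,n]}$ and the bonds outside $[1,n]$. Let $\Phi^\Lambda=E[\Phi\mid\mathcal G]$, computed in the chain $[1-\Lambda,n+\Lambda]$. This function is odd, vanishes off $\mathcal O$, and is obtained on $\mathcal O$ by averaging over the interior beads.

\medskip\noindent\textbf{The conditional mean is small.} We claim that for large $n$
\begin{equation}\label{small}
\|\Phi^n\|_{(2)}\le C\sqrt n\,\big(M^{-1}+\theta^{1/(d+1)}\big)^{1/3}.
\end{equation}
By interpolation with $L^4$, it suffices to bound the $L^1$ norm in the chain $[1-n,2n]$ by $C\sqrt n(M^{-1}+\theta^{1/(d+1)})$. That norm equals $E[\Phi Y]$ for some function $Y$ of $S_{[1,n]}$ and the outside bonds, with $|Y|\le1$. Replace $\Phi$ by $\sum_qF_{I_q}$, where $I_1,\dots,I_4$ are the quarters of $[1,n]$. Then cut at the five ends of these quarters. The two errors are at most $C\sqrt n/M$ and $C\sqrt{n\theta}$. What remains is at most $\sqrt n\|h\|_1$, where
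\[
h(y)\,dy=\tilde E\Big[n^{-1/2}\sum_qF_{I_q};\ n^{-1/2}S_{[1,n]}\in dy\Big].
\]
The Fourier transform of $h$ is
\[
\hat h(\xi)=4\,\tilde E\big[n^{-1/2}F_{I_1}e^{i\xi\cdot S_{I_1}/\sqrt n}\big]\,\hat p_{n/4}(\xi/\sqrt n)^3 .
\]
The expectation here is bounded by $C$, and tends to zero for each $\xi$. By (\ref{local}) and Plancherel's theorem, $\int|\hat p_{n/4}(\xi/\sqrt n)|^2d\xi\le C$. Bounding the third factor $\hat p_{n/4}$ by (\ref{local}), we get $\limsup_n\|h\|_\infty\le C\theta$. Also $\int_{|y|>R}|h|\le C/R$. Taking $R=\theta^{-1/(d+1)}$ proves (\ref{small}).

Set $F'=(F_{[1,n]}-\Phi+\Phi^n)/n'$, which has a window of length $3n$. By (\ref{window}) and (\ref{small}), we can fix $M$ large and $\theta$ small, depending only on $d$, so that $\|F'\|_*\le1/2$ for all large $n$. Then
\[
\mathcal N(F)\le K_0/2+[[\Phi-\Phi^n]]/n',
\]
and it remains to show that the last term tends to zero.

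\medskip\noindent\textbf{The effect of distant beads.} In the chain $[1,N]$, put $\Phi_k=\tau_k\Phi$. Define $\Phi_k^\Lambda$ as above, using the chain $[k+1-\Lambda,k+n+\Lambda]\cap[1,N]$. Passing from $\Lambda$ to $2\Lambda$ reweights the conditional law of the interior beads by a factor $\Xi\le1$, which is their interaction with the added beads. Hence
\[
|\Phi_k^{2\Lambda}-\Phi_k^\Lambda|\le2M\sqrt n\,E^\Lambda[1-\Xi],
\]
where $E^\Lambda$ is the conditional expectation defining $\Phi_k^\Lambda$. After cutting at the ends of the smaller chain, $E^\Lambda$ is a true conditional expectation, and (\ref{local}) gives $\tilde E[1-\Xi]\le Cn\Lambda^{-3/2}$. So
\[
\|\Phi_k^{2\Lambda}-\Phi_k^\Lambda\|_{(2)}\le CMn\Lambda^{-3/4}.
\]
Apply (\ref{overlap}) with $w=5\Lambda$, and sum over $\Lambda=n,2n,4n,\dots$. For admissible $\psi$ we obtain
\begin{equation}\label{far}
\Big\|L^{-1/2}\sum_k\psi_k(\Phi_k^\infty-\Phi_k^n)\Big\|_2\le CMn^{3/4}.
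\end{equation}

\medskip\noindent\textbf{Local relaxation.} Condition on $\tau_k\mathcal G$ in the whole chain. On $\tau_k\mathcal O$, the interior beads have a Gaussian bridge law, restricted to a convex set and reweighted by their repulsive energy. This energy lies between $0$ and $n\|v\|_\infty(n+m_k)$, where $m_k$ counts the other beads within distance $n+\rho$ of $X_k$. A Gaussian law restricted to a convex set satisfies the Poincar\'e inequality with the same constant, and a perturbation of the energy with oscillation $b$ multiplies this constant by at most $e^b$ (see \cite{BGL}). By Lemma \ref{crowd}, the resulting random constant has bounded mean. Therefore
\[
|E[f(\Phi_k-\Phi_k^\infty)]|\le K(n)\Big(\sum_{k<i<k+n}E|\nabla_if|^2\Big)^{1/2}.
\]
Summing over $k$ and using (\ref{kv}) gives $[L^{-1/2}\sum\psi_k(\Phi_k-\Phi_k^\infty)]\le K(n)/L$. Together with (\ref{far}) this shows that $[[\Phi-\Phi^n]]\le CMn^{3/4}$, as required. \qed

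\medskip
We now combine Propositions \ref{stretch} and \ref{bg}. There are two settings, in both of which $L\to\infty$.
\begin{itemize}
\item[(a)] $N=L$ and $i_0=0$. A test function is a smooth $\phi$ on $[0,1]$ whose derivative has compact support in $(0,1)$.
\item[(b)] $i_0/L\to\infty$ and $(N-i_0)/L\to\infty$. A test function is any $\phi\in C_c^\infty(\R)$.
\end{itemize}
Given a test function, put $Y_l=L\phi((l-i_0)/L)$ and $\psi_k=Y_k-Y_{k-1}$.

\begin{prop}\label{tension}
For each $\delta>0$ there is $z\in\R^d$ such that, for every test function,
\[
\limsup_{L\to\infty}\Big[L^{-1/2}\sum_k\psi_k(\partial_kH-z\cdot\eta_k)\Big]\le K(\phi)\,\delta .
\]
\end{prop}
\textbf{Proof.} Apply Proposition \ref{stretch}. Fix a small $\lambda>0$, and choose $j$ so that $n=n_j$ lies in $[\lambda L,3\lambda L]$. Below, $K$ and the constants in $O(\cdot)$ do not depend on $\delta$ or $\lambda$. Let $V_m^1,V_m^2$ be the fields for the intervals $(m,m+n]$ and $(m+n,m+2n]$. In the two settings put, respectively,
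\[
V=\frac1n\sum_m\psi_mV_m^1,\qquad V=\frac1{n^2}\sum_mY_m(V_m^1-V_m^2).
\]
If every $w_k$ were equal to $1$, the displacement of bead $l$ would be an average of $Y_{l'}-Y_0$ over $|l'-l|\le2n$, and so would equal $Y_l-Y_0+O(\lambda L)$. The actual coefficients change this by at most $K\delta L$ in $L^2$. In setting (b) this uses the equality of the two sums in Proposition \ref{stretch}(b), which ensures that $V_m^1-V_m^2$ displaces only the beads between $m$ and $m+2n$.

The field $\sum\psi_k\partial_k$ has displacement $Y_l-Y_0$, and both fields displace only $O(L)$ beads. Let $G$ be the divergence of $V$. By (\ref{parts}) and (\ref{kv}),
\[
\Big[L^{-1/2}\Big(\sum_k\psi_k\partial_kH-G\Big)\Big]\le K(\delta+\lambda).
\]

For fixed $\lambda$, the function $G$ is within $o(\sqrt L)$ in $L^1$ of $n^{-1}\sum_m\psi'_m\tau_mG_j$. Here $\psi'_m=\psi_m$ in setting (a), and $\psi'_m=(Y_m-Y_{m-n})/n$ in setting (b). By (\ref{overlap}), replacing $G_j$ by $\sum_{p\in P_j}\tau_p\Gamma$ causes an $L^2$ error of at most $K\delta\sqrt L$. The result is
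\[
\frac{2^{j-i}}{n}\sum_k\big(\psi_k+O(\lambda)\big)\tau_k\Gamma ,
\]
a sum with $O(L)$ terms and deterministic coefficients. Let $F=\Gamma\lim_j2^{j-i}/n_j$, which does not depend on $\lambda$ or $\phi$. Use (\ref{overlap}) again, and let $L\to\infty$ and then $\lambda\to0$. We get
\[
\limsup_{L\to\infty}\Big[L^{-1/2}\sum_k\psi_k(\partial_kH-\tau_kF)\Big]\le K\delta .
\]
Finally choose $z$ with $[[F-z\cdot\eta_1]]\le\delta$, and use a partition of unity to write $\psi$ as a fixed linear combination of admissible sequences. \qed

\section{The scaling limit}\label{s6}

Interpolate linearly between the beads and, in either setting, put
\[
u^L_t(x)=L^{-1/2}\big(X_{i_0+Lx}(L^2t)-X_{i_0}(0)\big).
\]
With $\sigma$ as in Proposition \ref{static}, and $\dot W$ an $\R^d$ valued space-time white noise, consider
\begin{equation}\label{spde}
\frac{\partial u}{\partial t}=\frac1{\sigma^2}\frac{\partial^2u}{\partial x^2}+\sqrt2\,\dot W .
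\end{equation}
Our main result is the following.

\begin{theorem}\label{limit}
For each $d\ge5$ there is $\varepsilon_0(d)>0$ such that the following hold whenever $\varepsilon\le\varepsilon_0(d)$. Convergence is in law, for the topology of locally uniform convergence.
\begin{itemize}
\item[(a)] If $L=N\to\infty$ and $i_0=0$, then $u^L$ converges to the solution of (\ref{spde}) on $[0,1]$ with Neumann boundary conditions.
\item[(b)] If $L$, $i_0/L$ and $(N-i_0)/L$ tend to infinity, then $u^L$ converges to the solution of (\ref{spde}) on $\R$.
\end{itemize}
In both cases $u_0/\sigma$ is a standard Brownian motion, two sided in case (b), which is independent of the noise.
\end{theorem}
\textbf{Remarks}

\noindent\textbf{1.} By part (a), the $m$th cosine mode of the chain is asymptotically an Ornstein--Uhlenbeck process with relaxation time $\sigma^2N^2/\pi^2m^2$.

\noindent\textbf{2.} Up to a linear change of scale, the limit in part (b) is the stationary pinned string of \cite{MT}. For it, $t\mapsto u_t(0)$ is a fractional Brownian motion of index $1/4$. Moments converge by (\ref{holder}) below, so
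\[
E|X_i(t)-X_i(0)|^2\sim2d\sigma\sqrt{t/\pi}
\]
whenever $t\to\infty$ with $\sqrt t=o(i\wedge(N-i))$.

\medskip\noindent\textbf{Proof of Theorem \ref{limit}: tightness.} We use time reversal, as in Lyons and Zheng \cite{LZ}. Let $0<t\le N^2$, and let $\bar X$ be the average of $m=\lceil\sqrt t\,\rceil$ consecutive beads including $X_i$. Write the equation for $\bar X$ forwards and backwards on $[0,t]$. By reversibility and translation invariance, the drifts cancel on subtraction. So $\bar X(t)-\bar X(0)$ is half the difference of two centred Gaussian vectors, each with covariance $2t/m$ times the identity. By Lemma \ref{sums}, $\|X_i-\bar X\|_p\le C\sqrt{m-1}$. Therefore, for every $p$ and for $|t-s|\le N^2$,
\begin{equation}\label{holder}
\|X_i(t)-X_l(s)\|_p\le C\big(|i-l|^{1/2}+|t-s|^{1/4}\big).
\end{equation}
Kolmogorov's criterion gives tightness. It also bounds all moments of the supremum of $|u^L|$ over a compact set.

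\medskip\noindent\textbf{Proof of Theorem \ref{limit}: identification of the limit.} For a test function $\phi$ put
\[
(u^L_t,\phi)_L=L^{-2}\sum_lY_l\,u^L_t\Big(\frac{l-i_0}L\Big),\qquad M^L_t(\phi)=\sqrt2\,L^{-5/2}\sum_lY_lW_l(L^2t).
\]
By (\ref{sde}) and (\ref{parts}), the first coordinate of $(u^L_t-u^L_0,\phi)_L-M_t^L(\phi)$ equals
\[
-\int_0^tL^{-1/2}\sum_k\psi_k\,\partial_kH(\eta(L^2s))\,ds .
\]
Fix a countable dense family of test functions, and pass to a subsequence along which $(u^L,M^L)$ converges to some $(u,M)$. Then $M_t(\phi)$ has the form $\sqrt2\int_0^t\!\int\phi\,dW$ for a white noise $W$. Its increments after any time are independent of $(u,M)$ up to that time, since this is true before the limit. By Proposition \ref{static} and rotation invariance, $u_t-u_t(0)$ is $\sigma$ times a standard Brownian motion for each $t$.

Write $(u,\phi)=\int u\phi\,dx$. Summation by parts shows that $-L^{-1/2}\sum\psi_k\eta_k(L^2s)$ converges to $(u_s,\phi'')$. By Proposition \ref{tension}, stationarity and Fatou's lemma, for each $\delta$ there is a $z$ such that
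\begin{equation}\label{weak}
E\Big|(u^1_t-u^1_0,\phi)-M^1_t(\phi)-z\cdot\int_0^t(u_s,\phi'')\,ds\Big|\le K(\phi)(1+t)\delta
\end{equation}
for all $\phi$ and $t$. As $z$ varies, the integral terms form a finite dimensional subspace of a product of $L^1$ spaces indexed by $(\phi,t)$. Such a subspace is closed. So for some $z$ the left hand side of (\ref{weak}) vanishes identically. The law of $(u,M)$ is invariant under reflection of each coordinate, so we may take $z=(z_1,0,\dots,0)$.

To find $z_1$, take $\phi\ne0$ with zero integral and with compact support in the interior. Then $E[(u_t^1,\phi)^2]$ does not depend on $t$, and
\[
E[(u^1_t,\phi)(u^1_t,\phi'')]=-\sigma^2\|\phi\|_2^2 .
\]
It\^o's formula gives $-2z_1\sigma^2+2=0$, so $z_1=\sigma^{-2}$. By symmetry the same equation holds for every coordinate. Thus $u$ satisfies the weak form of (\ref{spde}).

It remains to note that this determines the law of $u$. In case (a), the functions $\cos(\pi mx)$ are limits in $H^2$ of test functions, so each cosine coefficient solves its Ornstein--Uhlenbeck equation. In case (b), $u$ is tempered by (\ref{holder}). Its difference from the mild solution is then a tempered solution of the heat equation with zero initial value, and so vanishes. \qed

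\section{Hitting points}\label{s7}

Fix $r>0$. Let $\mathcal V_N(t)$ be the volume of the set of points that come within distance less than $r$ of some bead during $[0,t]$. Its mean is subadditive, so we can define
\[
k_N=\lim_{t\to\infty}\frac{E\mathcal V_N(t)}t=\inf_{t>0}\frac{E\mathcal V_N(t)}t .
\]
This is the rate at which the polymer finds new targets, when these are scattered with unit density. It has order $N$ if the beads search essentially independently. It is smaller if the chain keeps returning to places it has already visited. The dividing line turns out to be the one found in \cite{MT} for recurrence of the string.

\begin{theorem}\label{hit}
Suppose that $d\ge5$ and $\varepsilon\le\varepsilon_0(d)$.
\begin{itemize}
\item[(a)] If $d=5$ then $k_N\le K\sqrt N$, and if $d=6$ then $k_N/N\to0$.
\item[(b)] If $d\ge7$ then $K^{-1}N\le k_N\le KN$.
\end{itemize}
\end{theorem}
\textbf{Proof of Theorem \ref{hit} in $d\le6$.} Cover the chain by $\lceil N/L\rceil$ intervals of $L$ bonds. In time $L^2$ one such interval sweeps a volume of at most $L^{d/2}m_L$. Here $m_L$ is the volume of the $r/\sqrt L$ neighbourhood of $u^L([0,1]^2)$, with $i_0$ the left end of the interval. All moments of $m_L$ are bounded, by (\ref{holder}). Hence $k_N\le KNL^{d/2-3}$. Taking $L=N$ settles the case $d=5$. Taking $L=1$ gives the upper bound in (b).

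For $d=6$ take $L=\lfloor\sqrt N\rfloor$. Theorem 1(b) of \cite{MT} states that a random string indexed by $\R$, in dimension $d\ge6$, almost surely misses any given point at all positive times. By Fubini's theorem its range has zero volume, and so does the Brownian path $u_0$. Theorem \ref{limit}(b) now shows that $E[m_L]\to0$, uniformly over the intervals lying at least $N^{3/4}$ bonds from the ends. The other intervals form a vanishing fraction of the total. So $k_N/N\to0$. \qed

\medskip\noindent\textbf{Proof of Theorem \ref{hit} in $d\ge7$.} We first show that, for every interval $J$,
\begin{equation}\label{force}
\Big\|\sum_{k\in J}\partial_kH\Big\|_2\le K\sqrt{|J|}.
\end{equation}
The sum is the first coordinate of $S_J+\sum_I|I\cap J|\nabla v(S_I)$, and Lemma \ref{sums} bounds $S_J$. For $w=2,4,8,\dots$, assign each $I$ with $w\le|I|<2w$ to the first cell $Q$ that it contains in a grid of mesh $w/2$. The terms assigned to $Q$ form an odd function with a window of length at most $4w$, bounded by $K(w\wedge|J|)D_Q$. At most $C(1+|J|/w)$ cells contribute. By Lemmas \ref{sums} and \ref{contacts}, their total has norm at most $K\sqrt{|J|}\,w^{(6-d)/4}$. Summing over $w$ proves (\ref{force}).

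The process $X$ is reversible for the infinite measure $\nu=dX_0\otimes\mu_N$. Under $\nu$ each $X_i$ has Lebesgue distribution, independently of the bonds. Let $\tau$ be the first time that some bead is at distance less than $r$ from the origin, and let $f(X)=E_X[e^{-\lambda\tau}]$. If $P_t$ is the semigroup, then $0\le f\le1$ and $e^{-\lambda t}P_tf\le f$. Hence
\[
\int f(f-P_tf)\,d\nu\le\int(f-e^{-\lambda t}P_tf)\,d\nu\le\lambda t\int f\,d\nu .
\]
So $f$ is in the domain of the Dirichlet form. By translation invariance,
\begin{equation}\label{energy}
\int|\nabla f|^2d\nu\le\lambda\int f\,d\nu=\lambda^2\int_0^\infty e^{-\lambda t}E\mathcal V_N(t)\,dt .
\end{equation}
The right hand side tends to $k_N$ as $\lambda\to0$.

We bound the energy from below by spreading out the position of each bead, one scale at a time. Let $q_0$ be a smooth probability density supported in $\{|y|<r\}$, and let $q_j(y)=2^{-jd}q_0(2^{-j}y)$. Write $q_j-q_{j+1}=\nabla\cdot\Theta_j$ with $\Theta_j$ smooth and compactly supported. By scaling we can arrange that $\|\Theta_j\|_1\le K2^j$ and $\|\Theta_j\|_2\le K2^{j(1-d/2)}$. Put
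\[
b_j=\sum_{i=0}^N\int f\,q_j(X_i)\,d\nu .
\]
Then $b_0=N+1$, and $b_j\to0$ because $f\in L^1(\nu)$.

For an integer $\ell\ge1$, let $\mathcal D_i=\sum_l(1-|l-i|/\ell)_+\nabla_l$. Integration by parts gives
\[
b_j-b_{j+1}=\sum_i\int\Theta_j(X_i)\cdot\big(f\,\mathcal D_iH-\mathcal D_if\big)\,d\nu .
\]
By (\ref{force}), $E|\mathcal D_iH|\le K\ell^{-1/2}$. Each $\nabla_lf$ occurs for at most $2\ell$ values of $i$. Hence
\[
b_j-b_{j+1}\le KN2^j\ell^{-1/2}+K\sqrt N\,\ell\,2^{j(1-d/2)}\|\nabla f\|_{L^2(\nu)} .
\]
Take $\ell=\Lambda5^j$. Both terms are summable in $j$, since $4<5<2^{5/2}$. For a large constant $\Lambda$, the first terms sum to at most $N/2$. So $\|\nabla f\|^2_{L^2(\nu)}\ge N/K$ for every $\lambda$, and (\ref{energy}) completes the proof. \qed

\end{document}
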